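\documentclass[11pt]{amsart}
\usepackage{lmodern,microtype,amsmath,amssymb,amsthm,mathtools,enumitem}
\usepackage[colorlinks=true]{hyperref}
\usepackage[margin=1.08in]{geometry}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{Claim}[theorem]{Claim}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\G}{\mathbb G}
\newcommand{\Sph}{\mathbb S}
\newcommand{\bC}{\mathbf C}
\newcommand{\be}{\mathbf e}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}
\newcommand{\cT}{\mathcal T}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\fd}{\mathfrak d}
\newcommand{\ii}{\mathrm i}
\newcommand{\eps}{\varepsilon}
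\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title[Rigidity of pairs of planes]{Stationary integral cycles asymptotic to a pair of oriented $n$-planes in arbitrary codimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Suppose that two oriented $n$-planes $P,Q\subset\R^N$, possibly with $P\cap Q\ne0$, satisfy the Lawlor--Nance angle criterion strictly. We show that a stationary integral cycle with tangent cone $[P]+[Q]$ at infinity is a sum of two affine planes, and that a stationary integral cycle close to $[P]+[Q]$ in a ball splits into two smooth sheets. For distinct planes which do not span $\R^N$, both statements fail whenever the strict inequality fails. We also extend the Li--Wang classification of Lawlor necks to every codimension, and prove rigidity for transverse pairs in $\R^{2n}$ which violate the criterion slightly.
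\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $N>n\ge2$. The relative position of two oriented $n$-dimensional subspaces $P,Q\subset\R^N$ is recorded by their characterizing angles $0\le\theta_1\le\dots\le\theta_n\le\pi-\theta_{n-1}$. In terms of these, the orienting unit $n$-vectors are
\[
 \xi_P=e_1\wedge\dots\wedge e_n,\qquad
 \xi_Q=\bigwedge_{j=1}^n(\cos\theta_j\,e_j+\sin\theta_j\,f_j),
\]
where the $e_j,f_j$ are orthonormal, and $f_j$ is needed only if $\sin\theta_j\neq0$. Put
\[
 \fd(P,Q):=\theta_1+\dots+\theta_{n-1}-\theta_n .
\]
The angle criterion of Nance \cite{Nance} and Lawlor \cite{Lawlor} states that a nonzero cycle $[P]+[Q]$ minimizes area exactly when $\fd(P,Q)\ge0$.

We call a stationary integral $n$-cycle $T$ in $\R^N$ \emph{asymptotic to $[P]+[Q]$} if, with $\eta_R(z):=z/R$, there is some sequence $R_i\to\infty$ along which
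\[
 (\eta_{R_i})_\#T\to[P]+[Q]\ \text{ as currents},\qquad
 (\eta_{R_i})_\#|T|\to|P|+|Q|\ \text{ as varifolds}.
\]

Such cycles have mostly been studied when $N=2n$ and $P\cap Q=0$. If moreover $\fd(P,Q)=0$, X.~Li and Z.~Wang \cite{LW} proved that $T$ is a pair of planes or a Lawlor neck. Their theorem followed work of Imagi, Joyce and Oliveira dos Santos \cite{IJS}, of Y.~Li and Sz\'ekelyhidi \cite{LS}, and of Lee \cite{Lee}. The case $\fd(P,Q)>0$ is deferred in \cite{LW} to future work. Chang, Qiu and Zhang \cite[Theorem 1.2]{CQZ} have since settled it when $T$, and hence the transverse pair, is special Lagrangian. In arbitrary codimension, Edelen, Franco Reyna and Minter \cite{EFM} classified the two-dimensional area-minimizers of density two at infinity.

Our main result is the following.

\begin{theorem}\label{thm:main}
Let $P,Q\subset\R^N$ be oriented $n$-planes, $n\ge2$, and let $T$ be a stationary integral $n$-cycle in $\R^N$ asymptotic to $[P]+[Q]$.
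\begin{enumerate}[label={\normalfont(\roman*)}]
\item\label{it:strict} If $\fd(P,Q)>0$, then $T=[a+P]+[a'+Q]$ for some $a,a'\in\R^N$. No assumption is made on $P\cap Q$.
\item\label{it:equal} If $\fd(P,Q)=0$ and $P\cap Q=0$, then either $T=[a+P]+[a'+Q]$, or $T$ is a translate of a Lawlor neck in $P+Q$.
\item\label{it:gap} For every $\theta_*>0$ there is $\eps=\eps(n,\theta_*)>0$ such that, if $N=2n$, $\theta_1\ge\theta_*$ and $-\eps<\fd(P,Q)<0$, then $T$ is a translate of $[P]+[Q]$.
\end{enumerate}
\end{theorem}

In the setting of \cite{LW}, the classification therefore holds on an open set of transverse pairs containing all the area-minimizing ones. Parts \ref{it:equal} and \ref{it:gap} use the theorem of Li and Wang, while part \ref{it:strict} does not. In \ref{it:strict} the cone may have a singular link, so that no asymptotic expansion of $T$ is available in advance. Instead we prove an excess decay estimate, which also yields a regularity theorem. We call a cycle \emph{$\Lambda$-stationary} if its generalized mean curvature is bounded by $\Lambda$; see Section \ref{sec:prelim}.

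\begin{theorem}\label{thm:local}
Suppose $\fd(P,Q)>0$. Let $T_i$ be $\Lambda_i$-stationary integral $n$-cycles in $B_1\subset\R^N$, with $\Lambda_i\to0$, which converge to $[P]+[Q]$ as currents and to $|P|+|Q|$ as varifolds. Then for all large $i$,
\[
 T_i=[M_i^P]+[M_i^Q]\qquad\text{in }B_{1/2},
\]
where $M_i^E$, for $E\in\{P,Q\}$, is a $\Lambda_i$-stationary graph over $E\cap B_{1/2}$. The graphing functions tend to zero in $C^{1,\alpha}$ for every $\alpha<1$, and are smooth if $\Lambda_i=0$.
\end{theorem}

By isometric embedding, this applies to stationary integral cycles in smooth Riemannian manifolds. If one tangent cone at a point is such a pair, as a current and as a varifold, then near that point the cycle is the sum of two smooth minimal submanifolds. In particular, the tangent cone there is unique.

The closest earlier result we know is due to Liu \cite{Liu}. He showed that self-intersections of certain area-minimizers persist under perturbation of the metric, under an angle condition of sharp asymptotic order. Theorem \ref{thm:local} needs only stationarity, and reaches the exact threshold. Unlike the excess decay theory of Simon \cite{Simon93}, it does not require points of high density along $P\cap Q$. When $\fd(P,Q)=0$ the excess can concentrate along $P\cap Q$; see Y.~Li \cite{YLi} for special Lagrangians in $\C^3$.

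The hypotheses of \ref{it:strict} and \ref{it:equal} are optimal, and \ref{it:gap} fails for $N>2n$:

\begin{proposition}\label{prop:sharp}
Let $\xi_P\ne\xi_Q$ and $P+Q\ne\R^N$. Suppose that either $\fd(P,Q)<0$, or $\fd(P,Q)=0$ and $P\cap Q\neq0$. Then there is a connected, properly embedded, oriented minimal submanifold of $\R^N$ asymptotic to $[P]+[Q]$ which is not the product of a Lawlor neck with $\R^k$ for any $k\ge0$.
\end{proposition}

The examples with $\fd=0$ are due to Joyce \cite{Joyce}. Those with $\fd<0$ are a variant of Lawlor's construction; they include the catenoid and, for $n=2$, belong to the family of Hoffman and Osserman \cite{HO}. Together with the Lawlor necks and Theorem \ref{thm:main}\ref{it:strict}, they give:

\begin{corollary}
Let $\xi_P\ne\xi_Q$ and $P+Q\ne\R^N$. Then $\fd(P,Q)>0$ if and only if every stationary integral cycle asymptotic to $[P]+[Q]$ is a sum of two affine planes.
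\end{corollary}

Shrinking the same examples shows that, among these pairs, Theorem \ref{thm:local} also holds only if $\fd>0$. We do not classify the cycles asymptotic to the pairs in Proposition \ref{prop:sharp}. Nor do we know whether \ref{it:gap} holds for all transverse pairs with $\fd<0$.

\subsection{Sketch of the proof}
Suppose $\fd(P,Q)>0$. This condition is open, so the pair remains calibrated when the inner product is perturbed. In Section \ref{sec:trace} we average the calibrations belonging to finitely many perturbations. The result is a calibration $\varphi$ which has nondegenerate maxima at $\xi_P,\xi_Q$ and no other maxima.

In Section \ref{sec:decay} we prove that the $L^2$ distance of the tangent planes from a nearby pair of planes decays at smaller scales. The main point is that this excess does not concentrate where the two sheets meet. To see this, we compare the first variation along a vector field $X$ with Stokes' formula for $\iota_X\varphi$. Lee \cite[Theorem 3.5]{Lee} makes this comparison at infinity for the position vector. We take $X$ radial only in the directions of $P+Q$ orthogonal to $P\cap Q$, in the spirit of \cite{Simon93}. The errors are controlled by a Hardy-type inequality, which also comes from Stokes' formula and uses $n-\dim(P\cap Q)\ge3$. Iteration gives a pointwise bound for the tilt, and with it Theorems \ref{thm:main}\ref{it:strict} and \ref{thm:local}.

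For \ref{it:equal}, the same vector field shows that the ends of $T$ have no flux, and this reduces the codimension. For \ref{it:gap}, a sequence of counterexamples converges after rescaling to a Lawlor neck. The normalized restrictions of the symplectic form then converge to a nonzero exact harmonic $2$-form on the neck, and we show that there is none.

\section{Preliminaries}\label{sec:prelim}

Our reference for currents and varifolds is \cite{Simon83}. We use freely the monotonicity formula and Allard's compactness and regularity theorems \cite{Allard}.

An \emph{integral $n$-cycle} in an open set $U\subset\R^N$ is an integer rectifiable $n$-current $T$ with locally finite mass and no boundary in $U$. Its varifold, mass measure and orientation are denoted by $|T|$, $\|T\|$ and $\xi_T$. Thus $\xi_T$ takes values in the set $\G$ of unit simple $n$-vectors. For $\xi\in\G$, let $\pi_\xi,\pi_\xi^\perp$ be the orthogonal projections onto the plane of $\xi$ and onto its complement, and put $\tr_\xi L:=\tr(\pi_\xi L)$. We call $T$ \emph{$\Lambda$-stationary} if
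\[
 \Big|\int\tr_{\xi_T}DX\,d\|T\|\Big|\le\Lambda\int|X|\,d\|T\|\qquad\text{for all }X\in C_c^\infty(U,\R^N),
\]
and \emph{stationary} if $\Lambda=0$. Inside integrals against $\|T\|$, functions on $\G$ are evaluated at $\xi_T$.

We rely on the following two results.

\begin{theorem}[Nance \cite{Nance}]\label{thm:nance}
If two oriented $m$-planes $P,Q$ in a $2m$-dimensional Euclidean space satisfy $\fd(P,Q)\ge0$, then they have a common calibration. That is, there is a constant $m$-form $\varphi$ with $\varphi(\xi_P)=\varphi(\xi_Q)=1$ and $\varphi(\eta)\le|\eta|$ for all simple $m$-vectors $\eta$.
\end{theorem}

\begin{theorem}[{Li--Wang \cite[Theorem 1.1]{LW}}]\label{thm:LW}
Suppose $N=2n$, $P\cap Q=0$ and $\fd(P,Q)=0$. If the blow-downs $(\eta_R)_\#T$ of a stationary integral $n$-cycle converge to $[P]+[Q]$ as $R\to\infty$, both as currents and as varifolds, then $T$ is a translate of $[P]+[Q]$ or of a Lawlor neck.
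\end{theorem}

For $n=2$ the Lawlor necks are the smooth conics asymptotic to $P\cup Q$, for an orthogonal complex structure in which $P,Q$ are complex lines. For $n\ge3$ they are recalled in Section \ref{sec:necks}.

\subsection{Coordinates adapted to a pair of planes}\label{sec:coord}
Set
\[
 S:=P\cap Q,\qquad m:=n-\dim S,\qquad W:=(P+Q)\cap S^\perp,\qquad P':=P\cap W,\quad Q':=Q\cap W,
\]
and assume $m\ge2$. Then $W=P'\oplus Q'$ has dimension $2m$. Orient $S,P',Q'$ so that $\xi_E=\xi_{E'}\wedge\xi_S$. Here and below, $E$ stands for either of $P,Q$. The characterizing angles of $P',Q'$ are the nonzero angles of $P,Q$, so $\fd(P',Q')=\fd(P,Q)$. Since $\theta_{n-1}\le\theta_n$,
\[
 \fd(P,Q)>0\quad\Longrightarrow\quad m\ge3 .
\]

Let $\Pi$ be the orthogonal projection onto $W$. For $z\in\R^N$ write $x:=\Pi z=p+q$ with $p\in P'$ and $q\in Q'$, and let $t$ be the orthogonal projection of $z$ onto $S$. Let $p^a,q^a$ be oriented orthonormal coordinates on $P',Q'$. Let $dt$ be the pullback of the volume form of $S$; if $S=0$, we set $dt=\xi_S=1$. The forms
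\[
 \alpha_P:=dp^1\wedge\dots\wedge dp^m\wedge dt,\qquad \alpha_Q:=dq^1\wedge\dots\wedge dq^m\wedge dt
\]
satisfy $\alpha_E(\xi_E)=1$. On $\G$ define $\tau(\xi):=\min\{|\xi-\xi_P|,|\xi-\xi_Q|\}$ and
\[
 \cZ:=\{\xi:\tr_\xi\Pi=0\},\qquad \cG_E:=\{\xi:|\xi-\xi_E|<\delta_0\},\qquad \cB:=\G\setminus(\cG_P\cup\cG_Q).
\]
Thus $\cZ$ consists of the planes contained in $W^\perp$. We take $\delta_0<|\xi_P-\xi_Q|/4$ so small that $\alpha_E>1/2$ on $\overline{\cG_E}$; in particular $\overline{\cG_E}\cap\cZ=\emptyset$. One more smallness condition on $\delta_0$ is imposed after Lemma \ref{lem:trace}. For a cycle $T$, put
\[
 \mu_T^E:=\|T\|\llcorner\{\xi_T\in\cG_E\},\qquad \mu_T^\cB:=\|T\|\llcorner\{\xi_T\in\cB\}.
\]
If $T_i\to[P]+[Q]$ as currents and as varifolds, then Reshetnyak's continuity theorem gives
\begin{equation}\label{eq:resh}
 \tau^2\,\|T_i\|\rightharpoonup0,\qquad \mu_{T_i}^E\rightharpoonup\cH^n\llcorner E .
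\end{equation}

\subsection{Cycles with prescribed tangent planes}

\begin{lemma}\label{lem:limit}
Let $m\ge2$. Let $T_i$ be $\Lambda_i$-stationary integral cycles in an open ball $B$, with bounded masses and $\Lambda_i\to0$. Suppose that
\[
 \int\dist\big(\xi_{T_i},\{\xi_P,\xi_Q\}\cup\cZ\big)\,d\|T_i\|\to0 .
\]
Then along a subsequence, $\mu_{T_i}^E$ converges in $B$ to a locally finite sum of measures $\cH^n\llcorner(a+E)$, with repetitions allowed, and $\mu_{T_i}^\cB$ converges to the mass measure of a stationary integral varifold.

In particular, a stationary integral cycle in $\R^N$ which is asymptotic to $[P]+[Q]$ and has $\tau=0$ almost everywhere is of the form $[a+P]+[a'+Q]$.
\end{lemma}

\begin{proof}
Along a subsequence, the images of $\|T_i\|$ under $z\mapsto(z,\xi_{T_i}(z))$ converge on $B\times\G$ to
\[
 \mu^P\otimes\delta_{\xi_P}+\mu^Q\otimes\delta_{\xi_Q}+\nu,
\]
where $\mu^E=\lim\mu^E_{T_i}$ and $\nu$ is supported in $B\times\cZ$. Forgetting the orientation, we obtain $V=\lim|T_i|$, which is stationary and integral. As unoriented planes, $P$ and $Q$ are distinct and are not contained in $W^\perp$. Hence $\mu^E$ is the restriction of $\|V\|$ to the set where the tangent plane is $E$.

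Let $e\in P$ and $f\in C_c^\infty(B)$. Since $m\ge2$, every term of $\iota_e\alpha_P$ contains some $dp^a$, and these $1$-forms vanish on $Q$ and on $W^\perp$. Therefore
\[
 0=\lim_{i\to\infty}T_i(df\wedge\iota_e\alpha_P)=\int\partial_ef\,d\mu^P .
\]
As $B$ is convex, $\mu^P$ is the restriction to $B$ of $(\cH^n\llcorner P)\otimes\lambda$ for some measure $\lambda$ on $P^\perp$. Its $n$-dimensional density at $z$ is $\lambda(\{\pi_P^\perp z\})$, and this is a positive integer $\mu^P$-almost everywhere. So $\mu^P$ has the stated form, and likewise $\mu^Q$. Removing these planes from $V$ leaves a stationary integral varifold with mass measure $\lim\mu^\cB_{T_i}$.

For the last assertion, apply this to the constant sequence in every ball. The cycle is a sum of translates of $[P]$ and $[Q]$, and the blow-down shows that there is exactly one of each.
\end{proof}

\section{A nondegenerate calibration and a trace inequality}\label{sec:trace}

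Suppose $m\ge2$ and $\fd(P,Q)\ge0$. Given a common calibration $\varphi'$ of $P',Q'$ in $W$, define
\begin{equation}\label{eq:F}
 \varphi:=\Pi^*\varphi'\wedge dt,\qquad F(\xi):=\tr_\xi\Pi-m\,\varphi(\xi),\quad\xi\in\G .
\end{equation}
The strict angle inequality is used through the next lemma.

\begin{lemma}[Trace inequality]\label{lem:trace}
The form $\varphi$ calibrates $P$ and $Q$, and $F\ge0$ on $\G$. If $\fd(P,Q)>0$, then $\varphi'$ can be chosen so that, for some $c>0$,
\[
 F^{-1}(0)=\{\xi_P,\xi_Q\}\cup\cZ,\qquad F\ge c\,\tau^2\ \text{ on }\{\varphi\ge1/2\}.
\]
\end{lemma}

When $\fd(P,Q)>0$ we fix this choice. We then decrease $\delta_0$ so that $\cG_E$ lies in a closed convex geodesic ball of $\G$ on which the Hessian of $F$ is positive definite.

The choice of $\varphi'$ is supplied by the following claim. For $m=3$, calibrations with exactly two calibrated planes appear in the work of Dadok and Harvey \cite{DH}.

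\begin{Claim}\label{claim:cal}
If $\fd(P',Q')>0$, then $P',Q'$ have a common calibration $\varphi'$ such that, for some $c>0$ and all unit simple $m$-vectors $\eta$ in $W$,
\[
 1-\varphi'(\eta)\ge c\min\{|\eta-\xi_{P'}|,|\eta-\xi_{Q'}|\}^2 .
\]
\end{Claim}

\begin{proof}
Let $g$ be the inner product of $W$. For $1\le a,b\le m$ set
\[
 g_{ab}^\pm:=g\pm s\,(dp^a\otimes dq^b+dq^b\otimes dp^a).
\]
These agree with $g$ on $P'$ and on $Q'$. The characterizing angles depend continuously on the inner product. Hence for a small fixed $s>0$, each $g_{ab}^\pm$ is an inner product in which $\fd(P',Q')>0$. Theorem \ref{thm:nance} gives constant forms $\varphi_{ab}^\pm$ which equal $1$ on $\xi_{P'},\xi_{Q'}$ and satisfy $\varphi_{ab}^\pm(\eta)\le|\eta|_{g_{ab}^\pm}$ for all simple $\eta$.

Let $|\eta|_g=1$, and let $u_a,v_b$ be the restrictions of $dp^a,dq^b$ to the plane of $\eta$. The eigenvalues of $u_a\otimes v_b+v_b\otimes u_a$ are $\langle u_a,v_b\rangle\pm|u_a||v_b|$ and $m-2$ zeros. So
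\[
 |\eta|_{g_{ab}^\pm}=\Big((1\pm s\langle u_a,v_b\rangle)^2-s^2|u_a|^2|v_b|^2\Big)^{1/2}
 \le1\pm s\langle u_a,v_b\rangle-\frac{s^2}4|u_a|^2|v_b|^2,
\]
provided $s$ is small. Let $\varphi'$ be the average of the $2m^2$ forms $\varphi^\pm_{ab}$. The terms linear in $s$ cancel, and
\[
 1-\varphi'(\eta)\ge\frac{s^2}{4m^2}\Big(\sum_a|u_a|^2\Big)\Big(\sum_b|v_b|^2\Big).
\]
The two sums are comparable to $\dist^2(\eta,\{\pm\xi_{Q'}\})$ and $\dist^2(\eta,\{\pm\xi_{P'}\})$, respectively. This proves the Claim outside any fixed neighborhood of $\{-\xi_{P'},-\xi_{Q'}\}$. Near these two points $\varphi'<0$, so it holds there too.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:trace}]
The plane of $\xi$ meets $S^\perp$ in dimension at least $m$. So there is an orthogonal factorization $\xi=\xi'\wedge\xi''$ into unit simple multivectors, with $\xi'\in\Lambda^mS^\perp$ and $J'':=dt(\xi'')\in[0,1]$. Write $(\Lambda^m\Pi)\xi'=J'\eta$, with $J'\in[0,1]$ and $\eta$ a unit simple $m$-vector in $W$. Then $\varphi(\xi)=J'J''\varphi'(\eta)\le1$, so $\varphi$ calibrates $P$ and $Q$. The arithmetic--geometric mean inequality gives $\tr_\xi\Pi\ge\tr_{\xi'}\Pi\ge m(J')^{2/m}$. Hence
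\begin{equation}\label{eq:Flower}
 F(\xi)\ge m\big((J')^{2/m}-J'\big)+mJ'\big(1-J''\varphi'(\eta)\big)\ge0 .
\end{equation}

Now let $\fd(P,Q)>0$, so that $m\ge3$, and take $\varphi'$ from Claim \ref{claim:cal}. If $J'=0$, then $F(\xi)=\tr_\xi\Pi$, which vanishes exactly on $\cZ$. If $0<J'<1$, then $F(\xi)>0$. If $J'\ge1/2$, as is the case when $\varphi(\xi)\ge1/2$, then \eqref{eq:Flower} gives
\[
 F(\xi)\ge c\big((1-J')+(1-J'')+(1-\varphi'(\eta))\big).
\]
Here $2(1-J')=|\xi'-\eta|^2$ and $2(1-J'')=|\xi''-\xi_S|^2$. With Claim \ref{claim:cal}, this gives $F(\xi)\ge c\,\tau(\xi)^2$.
\end{proof}

\section{Decay of the tilt excess}\label{sec:decay}

In this section $\fd(P,Q)>0$. For a pair $\bC=(P_1,Q_1)$ of oriented $n$-planes, define $\tau_\bC$ like $\tau$, with $P_1,Q_1$ in place of $P,Q$. Distances between pairs are measured in $\G\times\G$, and $\bC_0:=(P,Q)$. For a $\Lambda$-stationary cycle $T$, put
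\[
 \be(\bC,z,r):=r^{-n}\int_{B_r(z)}\tau_\bC^2\,d\|T\|+\Lambda r .
\]
We always take $\Lambda>0$, which is no restriction. Call $B_r(z)$ \emph{admissible} if $\mu_T^E(B_r(z))\le\frac32\omega_nr^n$ for both $E=P$ and $E=Q$.

\begin{proposition}\label{prop:decay}
There are $\lambda,\eps_0\in(0,1)$ and $C_0<\infty$ with the following property. Let $T$ be a $\Lambda$-stationary integral cycle in an admissible ball $B_r(z)$. Suppose $|\bC-\bC_0|\le\eps_0$ and $\be(\bC,z,r)\le\eps_0^2$. Then $B_{\lambda r}(z)$ is admissible, and there is a pair $\tilde\bC$ with
\[
 |\tilde\bC-\bC|^2\le C_0\,\be(\bC,z,r),\qquad \be(\tilde\bC,z,\lambda r)\le\tfrac12\,\be(\bC,z,r).
\]
\end{proposition}

\begin{corollary}\label{cor:tilt}
There are $\eps_1>0$ and $C<\infty$ with the following property. Let $T$ be a $\Lambda$-stationary integral cycle in an admissible ball $B_r(z)$, with $\be(\bC_0,z,r)\le\eps_1^2$. Then for every $j\ge0$ the ball $B_{\lambda^jr}(z)$ is admissible, and
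\[
 \be(\bC_0,z,\lambda^jr)\le C\,\be(\bC_0,z,r).
\]
If $z$ is a Lebesgue point of $\xi_T$ with density at least one, then $\tau(\xi_T(z))^2\le C\,\be(\bC_0,z,r)$.
\end{corollary}

\begin{proof}
Write $\be_0=\be(\bC_0,z,r)$. Iterating Proposition \ref{prop:decay} gives pairs $\bC_j$ with $\be(\bC_j,z,\lambda^jr)\le2^{-j}\be_0$ and $|\bC_{j+1}-\bC_j|^2\le C_02^{-j}\be_0$. Thus $|\bC_j-\bC_0|^2\le C\be_0$, and the iteration never stops if $\eps_1$ is small. Since $\tau\le\tau_{\bC_j}+|\bC_j-\bC_0|$ and the mass ratios are bounded, the first estimate follows. For the second, let $j\to\infty$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:decay}}
We may take $B_r(z)=B_1$. Consider $\Lambda_i$-stationary cycles $T_i$ for which $B_1$ is admissible, and pairs $(P_i,Q_i)\to(P,Q)$. Write $\tau_i:=\tau_{(P_i,Q_i)}$, and assume
\[
 \eps_i^2:=\int_{B_1}\tau_i^2\,d\|T_i\|+\Lambda_i\to0 .
\]
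It suffices to prove the conclusion along a subsequence, with $\lambda$ and $C_0$ depending only on $n,N$.

For large $i$ we have $\tau_i\ge\delta_0/2$ on $\cB$, so
\begin{equation}\label{eq:badmass}
 \mu_{T_i}^\cB(B_1)\le C\eps_i^2 .
\end{equation}
Apply Lemma \ref{lem:limit}, and fix $r_0=r_0(n)\in(0,1/10)$ with $2(1-100r_0^2)^{n/2}>3/2$. By admissibility, at most one of the planes in $\lim\mu^E_{T_i}$, counted with multiplicity, meets $B_{10r_0}$. Call it $\hat E$, and put $\hat E=\emptyset$ if there is none. In particular, for each $\lambda\le r_0$ the ball $B_\lambda$ is admissible for large $i$. The set $\hat S:=\hat P\cap\hat Q$ is empty or a translate of $S$. By monotonicity, $\spt T_i\to\hat P\cup\hat Q$ locally in $B_{10r_0}$ in the Hausdorff sense.

The operator $(\pi_{P_i}-\pi_{Q_i})^2$ commutes with $\pi_{P_i}$ and $\pi_{Q_i}$, and its limit has kernel $W^\perp$. So its spectral projection for the $2m$ largest eigenvalues preserves $P_i,Q_i$ and tends to $\Pi$. After moving $T_i,P_i,Q_i$ by rotations which tend to the identity, we may therefore assume that
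\begin{equation}\label{eq:preserve}
 \Pi(P_i)\subset P_i,\qquad\Pi(Q_i)\subset Q_i .
\end{equation}
This changes neither the limits above nor the two estimates that remain to be proved.

By Allard's theorem, on compact subsets of $B_{10r_0}\setminus\hat S$ the cycle $T_i$ consists of multiplicity one graphs of functions $u_i^E$ over domains in $E_i$, and $Du_i^E=O(\eps_i)$ locally in $C^{0,1/2}$. Their orientations are close to $\xi_E$, by the constancy theorem and $\eps_i\to0$. Hence $\tau_i=(1+o(1))|Du_i^E|$ on these graphs.

Identify $E_i$ with $E$ by rotations tending to the identity. The domains then exhaust the connected set $D_E\setminus\pi_E(\hat S)$, where $D_E:=\pi_E(\hat E\cap B_{10r_0})$. Let $c_i^E\in E_i^\perp$ be the value of $u_i^E$ at a fixed point, so that $c_i^E+E_i\to\hat E$. Along a subsequence,
\begin{equation}\label{eq:blowup}
 \eps_i^{-1}(u_i^E-c_i^E)\to v^E\quad\text{in }C^1_{\rm loc}(D_E\setminus\pi_E(\hat S)),\qquad\int|Dv^E|^2\le1 .
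\end{equation}
Since $\Lambda_i=o(\eps_i)$, the function $v^E$ is harmonic. It has finite energy and $\pi_E(\hat S)$ has zero capacity, so $v^E$ extends harmonically to $D_E$.

Suppose that $\hat S$ meets $\overline{B_{r_0}}$, and let $z_0$ be its point nearest to the origin. The affine $m$-planes $\Pi(c_i^P+P_i)$ and $\Pi(c_i^Q+Q_i)$ meet in a single point $o_i\in W$, and $o_i\to\Pi z_0$. Set
\[
 U_i(\sigma,\rho):=\{z\in B_{9r_0}:|\Pi z-o_i|<\sigma,\ |t|<\rho\}.
\]
If $\hat S$ misses $\overline{B_{r_0}}$, set $U_i(\sigma,\rho):=\emptyset$.

\begin{Claim}[Non-concentration]\label{claim:nc}
There is $C<\infty$ such that for every $\sigma\in(0,r_0/3)$,
\[
 \limsup_{i\to\infty}\ \eps_i^{-2}\int_{U_i(\sigma,r_0)}\tau_i^2\,d\|T_i\|\le C\sigma .
\]
\end{Claim}

Assuming the Claim, we finish the proof. If $\hat E$ misses $\overline{B_{r_0}}$, let $\tilde E_i:=E_i$. Otherwise $D_E\supset E\cap B_{9r_0}$, so
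\[
 |Dv^E(0)|\le C_1,\qquad|Dv^E(y)-Dv^E(0)|\le C_1|y|\quad\text{for }|y|\le r_0,
\]
with $C_1=C_1(n,N)$. In this case let $\tilde E_i$ be the graph of $\eps_iDv^E(0)$ over $E_i$. The pair $(\tilde P_i,\tilde Q_i)$ satisfies the first estimate of the Proposition. Write $\tilde\tau_i:=\tau_{(\tilde P_i,\tilde Q_i)}$.

For $\lambda\le r_0/2$, the set $B_\lambda\setminus U_i(\sigma,r_0)$ stays away from $\hat S$. So \eqref{eq:blowup} gives
\[
 \limsup_{i\to\infty}\ \eps_i^{-2}\int_{B_\lambda\setminus U_i(\sigma,r_0)}\tilde\tau_i^2\,d\|T_i\|\le C_2(n,N)\,\lambda^{n+2}.
\]
Moreover $\tilde\tau_i^2\le2\tau_i^2+C\eps_i^2$ everywhere, and $\|T_i\|(U_i(\sigma,r_0))\le C\sigma^m$ for large $i$. Using the Claim and then letting $\sigma\to0$, we obtain
\[
 \limsup_{i\to\infty}\ \eps_i^{-2}\,\be\big((\tilde P_i,\tilde Q_i),0,\lambda\big)\le C_2\lambda^2+\lambda .
\]
This is less than $1/2$ for small $\lambda=\lambda(n,N)$.\qed

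\subsection{Proof of Claim \ref{claim:nc}}
We may assume that $\hat S$ meets $\overline{B_{r_0}}$. Constants below may depend on the sequence, but not on $i$ or $\sigma$. All estimates hold for $i$ large depending on $\sigma$, and all integrals are against $\|T_i\|$.

In this proof the coordinates are adapted to $(P_i,Q_i)$. That is, we write
\[
 x:=\Pi z-o_i=p+q,\qquad p\in\Pi(P_i),\quad q\in\Pi(Q_i),
\]
and define $p^a,q^a,\alpha_E$ accordingly. We still have $\alpha_E\ge1/2$ on $\cG_E$. The function $q$ vanishes on $c_i^P+P_i$, and $p$ vanishes on $c_i^Q+Q_i$. Hence
\begin{equation}\label{eq:dpdq}
 |dq\circ\pi_\xi|\le C\tau_i(\xi)\ \text{ if }\xi\notin\cG_Q,\qquad
 |dp\circ\pi_\xi|\le C\tau_i(\xi)\ \text{ if }\xi\notin\cG_P .
\end{equation}
Define $h:=|q|$ where $\xi_{T_i}\in\cG_P$, $h:=|p|$ where $\xi_{T_i}\in\cG_Q$, and $h:=0$ elsewhere. By \eqref{eq:preserve} we have $p\in P_i$ and $q\in Q_i$, so
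\begin{equation}\label{eq:xperp}
 |\pi_{\xi_{T_i}}^\perp x|\le C(h+|x|\tau_i).
\end{equation}

We use three smooth cut-off functions with values in $[0,1]$. For $j=1,2$, let $\zeta_j(t)$ equal $1$ on $\{|t|\le(j+1)r_0\}$ and have support in $\{|t|<(j+2)r_0\}$. Let $\psi(x)$ equal $1$ on $\{|x|\le2\sigma\}$, have support in $\{|x|<3\sigma\}$, and satisfy $|D\psi|\le2/\sigma$. Put $\chi_j:=\zeta_j\psi$ in $B_{9r_0}$, and $\chi_j:=0$ outside. By the Hausdorff convergence, $\spt T_i\cap U_i(3\sigma,4r_0)\subset B_{7r_0}$. So the $\chi_j$ are legitimate test functions for $T_i$.

The collar $\cA:=U_i(3\sigma,4r_0)\setminus U_i(2\sigma,4r_0)$ lies in the graphical region. The functions $v^E$ and $Dv^E$ are bounded on $E\cap B_{8r_0}$. Thus \eqref{eq:blowup} gives
\begin{equation}\label{eq:collar}
 h+\tau_i\le C\eps_i\ \text{ on }\cA\cap\spt T_i,\qquad\|T_i\|(\cA)\le C\sigma^m .
\end{equation}

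\smallskip
\emph{Step 1: a Hardy-type inequality.} We show that
\begin{equation}\label{eq:hardy}
 \int\chi_2h^2\le C\sigma^2\eps_i^2 .
\end{equation}
Let
\[
 \beta:=\sum_{a=1}^m(-1)^{a-1}p^a\,dp^1\wedge\dots\wedge\widehat{dp^a}\wedge\dots\wedge dp^m\wedge dt .
\]
Then $d\beta=m\alpha_P$ and $d\zeta_2\wedge\beta=0$. Since $T_i$ is a cycle, it annihilates
\[
 d(\chi_2|q|^2\beta)=m\chi_2|q|^2\alpha_P+2\chi_2\langle q,dq\rangle\wedge\beta+\zeta_2|q|^2\,d\psi\wedge\beta .
\]
We evaluate this form on $\xi=\xi_{T_i}$. If $\xi\in\cG_P$, then by \eqref{eq:dpdq} the first two terms add up to at least
\[
 \chi_2\big(\tfrac32h^2-C\sigma h\tau_i\big)\ge\chi_2h^2-C\sigma^2\tau_i^2 ,
\]
and by \eqref{eq:collar} the third term is bounded by $C\eps_i^2\mathbf 1_\cA$. Suppose instead that $\xi\notin\cG_P$. Each of the three terms has coefficients $O(\sigma^2)$ and contains at least $m-1\ge2$ factors $dp^a$. By \eqref{eq:dpdq}, each is therefore bounded by $C\sigma^2\tau_i^2$. Integrating, we get
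\[
 \int_{\{\xi\in\cG_P\}}\chi_2h^2\le C(\sigma^2+\sigma^m)\eps_i^2 .
\]
Exchanging the roles of $P$ and $Q$ completes the proof of \eqref{eq:hardy}.

\smallskip
\emph{Step 2: comparing the first variation with Stokes' formula.} Define $G_i:=\tau_i^2$ on $\cG_P\cup\cG_Q$, and $G_i:=F$ on $\cB$. We show that
\begin{equation}\label{eq:G}
 \int_{U_i(2\sigma,2r_0)}G_i\le C\sigma\eps_i^2 .
\end{equation}

For a linear map $L$ of $\R^N$, let $L\cdot\xi:=\frac d{ds}\big|_{s=0}(\Lambda^ne^{sL})\xi$. Then
\begin{equation}\label{eq:derivation}
 L\cdot\xi=(\tr_\xi L)\,\xi+(\pi_\xi^\perp L\pi_\xi)\cdot\xi,
\end{equation}
and the last term is tangent to $\G$ at $\xi$. Let $\cT_E:=\R\xi_E\oplus T_{\xi_E}\G$, which is the set of all $L\cdot\xi_E$. Using $\R^N=P'\oplus Q'\oplus W^\perp$, grade $\Lambda^n\R^N$ by the number of factors from $P'$. Elements of $\cT_P$ have components only in degrees at least $m-1\ge2$, and elements of $\cT_Q$ only in degrees at most $1$. So $\cT_P\cap\cT_Q=0$.

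Since $\varphi|_\G$ attains its maximum $1$ at $\xi_E$, we have $\varphi=\langle\xi_E,\cdot\,\rangle$ on $\cT_E$. By the independence of $\cT_P$ and $\cT_Q$, there are constant forms $\varphi_i\to\varphi$ with $\varphi_i=\langle\xi_{E_i},\cdot\,\rangle$ on $\cT_{E_i}$ for both $E$. By Taylor's formula, $|1-\varphi_i|\le C\tau_i^2$ and $|\nabla^\G\varphi_i|\le C\tau_i$ on $\G$. With \eqref{eq:derivation}, this yields
\begin{equation}\label{eq:defect}
 |\tr_\xi L-\varphi_i(L\cdot\xi)|\le C|L|\,\tau_i^2+C|\pi_\xi^\perp L\pi_\xi|\,\tau_i .
\end{equation}

Put $F_i(\xi):=\tr_\xi\Pi-\varphi_i(\Pi\cdot\xi)$. Since $\varphi(\Pi\cdot\xi)=m\varphi(\xi)$, we have $F_i\to F$ in $C^2(\G)$. By \eqref{eq:preserve}, $|\pi_\xi^\perp\Pi\pi_\xi|\le C\tau_i$. So \eqref{eq:defect} shows that $F_i$ and its gradient vanish at $\xi_{P_i}$ and $\xi_{Q_i}$. The choice of $\delta_0$ then gives $F_i\ge c\tau_i^2$ on $\cG_P\cup\cG_Q$. On $\cB$ we have $F_i\ge F-o(1)\tau_i^2$. Altogether,
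\begin{equation}\label{eq:GF}
 G_i\le CF_i+o(1)\,\tau_i^2\qquad\text{on }\G .
\end{equation}

Now take $X:=\chi_1x$, so that $DX=\chi_1\Pi+x\otimes D\chi_1$. By Cartan's formula,
\[
 \int\varphi_i(DX\cdot\xi)=T_i(d\,\iota_X\varphi_i)=0,
\]
while $\big|\int\tr_\xi DX\big|\le C\sigma\Lambda_i$. Subtract these, apply \eqref{eq:defect} to $L=x\otimes D\chi_1$, and use \eqref{eq:xperp}. We obtain
\[
 \int\chi_1F_i\le C\sigma\Lambda_i+C\int|D\chi_1|\,(\sigma\tau_i^2+h\tau_i).
\]
Here $|D\chi_1|\le C\chi_2+2\sigma^{-1}\mathbf 1_\cA$. The first summand contributes at most $C\sigma\eps_i^2$, by \eqref{eq:hardy} and the Cauchy--Schwarz inequality. The second contributes at most $C\sigma^{m-1}\eps_i^2$, by \eqref{eq:collar}. Together with \eqref{eq:GF}, this proves \eqref{eq:G}.

\smallskip
\emph{Step 3: the remaining tangent planes.} Since $F$ vanishes on $\cZ$, the estimate \eqref{eq:G} does not directly control $\mu_i:=\mu^\cB_{T_i}$. The Claim follows once we show that
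\begin{equation}\label{eq:cover}
 \mu_i(U_i(\sigma,r_0))\le C\int_{U_i(2\sigma,2r_0)}G_i .
\end{equation}
Fix $K\ge6$ with
\begin{equation}\label{eq:K}
 (K-1)^n>K^n/2 .
\end{equation}
At $\mu_i$-almost every $z\in B_{7r_0}$, the measure $\mu_i$ has density at least one. For such $z$, let $r(z)$ be the largest $r\in(0,r_0]$ with $\mu_i(\overline{B_r(z)})\ge\frac12\omega_nr^n$. By \eqref{eq:badmass}, $r(z)^n\le C\eps_i^2$. We assert that for some $c>0$, all large $i$ and all such $z$,
\begin{equation}\label{eq:stop}
 \int_{B_{Kr(z)}(z)}G_i\ge c\,r(z)^n .
\end{equation}

If not, rescale a sequence of violating balls to $B_K$. The rescaled cycles have bounded mass by monotonicity, and $\int G_i\to0$ for them. By the description of $F^{-1}(0)$, Lemma \ref{lem:limit} applies. So the rescaled measures $\mu_i$ subconverge to the mass measure $\mu$ of a stationary integral varifold in $B_K$. By the definition of $r(z)$,
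\[
 \mu(\overline{B_1})\ge\tfrac12\omega_n,\qquad\mu(B_K)\le\tfrac12\omega_nK^n .
\]
But monotonicity at a point of $\spt\mu\cap\overline{B_1}$ gives $\mu(B_K)\ge\omega_n(K-1)^n$. This contradicts \eqref{eq:K}, and \eqref{eq:stop} follows.

By Vitali's covering lemma, there are disjoint balls $B_{Kr(z_j)}(z_j)$, with $z_j\in U_i(\sigma,r_0)\cap B_{7r_0}$, whose fivefold enlargements cover $\mu_i$-almost all of $U_i(\sigma,r_0)$. For large $i$ these balls lie in $U_i(2\sigma,2r_0)$, and $5Kr(z_j)\le r_0$. By the maximality of $r(z_j)$,
\[
 \mu_i(U_i(\sigma,r_0))\le\sum_j\tfrac12\omega_n(5Kr(z_j))^n .
\]
Now \eqref{eq:stop} gives \eqref{eq:cover}.\qed

\section{Necks for the remaining pairs}\label{sec:necks}

In this section we prove Proposition \ref{prop:sharp}. Put $\phi_j:=\theta_j$ for $j<n$, and $\phi_n:=\pi-\theta_n$. Then $\fd(P,Q)=\sum_j\phi_j-\pi$. As in \cite[Section 2.1]{LW}, setting $\ii e_j=f_j$ for $j<n$ and $\ii e_n=-f_n$ identifies $P+Q$ with a real subspace of $\C^n$, in such a way that
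\begin{equation}\label{eq:normal}
 [P]=[\R^n],\qquad[Q]=-\diag(e^{\ii\phi_1},\dots,e^{\ii\phi_n})_\#[\R^n].
\end{equation}

\subsection{The case $\fd(P,Q)<0$}
Let $b\ge0$, and let $a_1,\dots,a_n$ be positive numbers with $a_j\ge b^2$. Define
\[
 \cF(s):=\prod_j(1+a_js^2),\qquad\cP(s):=\frac{\cF(s)-1}{s^2},\qquad h(s):=\int_0^s\frac{ds'}{\sqrt{\cP(s')-b^2}},
\]
\[
 r_j:=\sqrt{a_j^{-1}+s^2},\qquad c_j:=\sqrt{1-b^2/a_j},\qquad
 \psi_j(s):=c_j\int_{-\infty}^s\frac{dh}{r_j^2},\qquad\gamma_j:=r_je^{\ii\psi_j}.
\]
Consider the map
\begin{equation}\label{eq:neck}
 \R\times\Sph^{n-1}\to\C^n\times\R,\qquad(s,u)\mapsto\big(\gamma_1(s)u_1,\dots,\gamma_n(s)u_n,\ b\,h(s)\big).
\end{equation}
For $b=0$ this is the Lawlor neck \cite{Lawlor}. We check that it is a minimal immersion for every $b$.

Let a dot denote $d/dh$, and put $\rho:=s^2/2$. Then $r_j\dot r_j=\dot\rho$ and $\dot\rho^2=\cF-1-b^2s^2$. Therefore
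\begin{equation}\label{eq:gamma}
 \bar\gamma_j\dot\gamma_j=\dot\rho+\ii c_j,\qquad|\dot\gamma_j|^2+b^2=\cF/r_j^2 .
\end{equation}
The first identity shows that $\ddot\gamma_j/\gamma_j$ is real. Differentiating the second then gives
\[
 \ddot\gamma_j=\cF\lambda_j\gamma_j,\qquad\text{where }\lambda_j:=r_j^{-2}\sum_{l\ne j}r_l^{-2}.
\]
Put $D:=\sum_ju_j^2/r_j^2$ and $g_s:=\sum_jr_j^2\,du_j^2$. By \eqref{eq:gamma}, the induced metric is
\begin{equation}\label{eq:metric}
 \cF D\,dh^2+g_s .
\end{equation}
The volume density of $g_s$ on $\Sph^{n-1}$ is a constant multiple of $\sqrt{\cF D}$. So the Laplacian of \eqref{eq:metric} is
\[
 (\cF D)^{-1}\partial_h^2+L,\qquad Lf:=D^{-1/2}\Div_{g_s}(D^{1/2}\nabla^{g_s}f).
\]
To compute $Lu_j$, use the confocal coordinates $y_j=r_ju_j$, $s>0$, on $\R^n$. In them the flat metric is $D\,d\rho^2+g_s$, and its Laplacian is $D^{-1}\cF^{-1/2}\partial_\rho(\cF^{1/2}\partial_\rho)+L$. Since $y_j$ is harmonic, $D\,Lu_j=-\lambda_ju_j$. Hence $\gamma_ju_j$ and $h$ are harmonic for \eqref{eq:metric}, and \eqref{eq:neck} is minimal.

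For $b>0$ the map is a proper embedding. Since $h=O(\log|s|)$ at infinity, its image, suitably oriented, is asymptotic to the pair \eqref{eq:normal} with $\phi_j=\psi_j(+\infty)$. If $\phi_j=0$, then $\gamma_j$ is real. So the image lies in $(P+Q)\times\R$, which we may regard as a subspace of $\R^N$.

It remains to realize all angles. On the simplex $\Sigma:=\{\alpha\in[0,\infty)^n:\sum_j\alpha_j\le1\}$, set $b^2:=1-\sum_j\alpha_j$, $a_j:=\alpha_j+b^2$ and
\[
 \Phi_j(\alpha):=\int_\R\frac{\sqrt{\alpha_ja_j}\ ds}{(1+a_js^2)\sqrt{\cP-b^2}} .
\]
This equals $\psi_j(+\infty)$ when all $a_l$ are positive. Since $\cP-b^2\ge\sum_la_l-b^2\ge1$, we have $0\le\Phi_j\le\pi\sqrt{\alpha_j}$. So $\Phi_j$ vanishes where $\alpha_j=0$. It is continuous at those points by this bound, and elsewhere by dominated convergence. Also $a_j\le\cP$ gives $\alpha_j/(\cP-b^2)\le a_j/\cP$, and
\begin{equation}\label{eq:arctan}
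 \sum_j\frac{a_j}{(1+a_js^2)\sqrt\cP}=\frac d{ds}\arctan\big(s\sqrt\cP\big).
\end{equation}
Hence $\sum_j\Phi_j\le\pi$, with equality when $b=0$. Thus $\Phi/\pi$ is a continuous self-map of $\Sigma$ which sends each face into itself. It has degree one, so it is surjective. If $\sum_j\phi_j<\pi$, any preimage of $\phi$ under $\Phi$ has $b>0$ and gives the required submanifold. This is not a product with a Lawlor neck, because such products are asymptotic to pairs with $\fd=0$.

\subsection{The case $\fd(P,Q)=0$ and $P\cap Q\ne0$}
Since $\xi_P\ne\xi_Q$, we have $\theta_n>0$, and hence $\theta_{n-1}>0$. So exactly $m\ge2$ of the $\phi_j$ are positive, and they add up to $\pi$. Take the functions $\gamma_1,\dots,\gamma_m,h$ of an $m$-dimensional Lawlor neck with these angles. Following Joyce \cite{Joyce}, define
\[
 Y:\R^m\times\R\to\C^{m+1},\qquad Y(y,s):=\Big(y_1\gamma_1,\dots,y_m\gamma_m,\ \tfrac12(s^2-|y|^2)+\ii h\Big).
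\]
This map is injective, and $|Y|\ge\frac12(s^2+|y|^2)$. By \eqref{eq:gamma} with $c_j=1$, it is Lagrangian. Its complex Jacobian determinant in the variables $(y,h)$ is
\[
 \gamma_1\cdots\gamma_m\,(s\sqrt\cP+\ii)\Big(1+\sum_jy_j^2/r_j^2\Big),
\]
which has constant argument by \eqref{eq:arctan}. So $Y$ is a proper special Lagrangian embedding, and is therefore minimal \cite{HL}.

The maps $R^{-1}Y(\sqrt R\,y,\sqrt R\,s)$ are uniformly proper and locally uniformly Lipschitz. As $R\to\infty$ they converge, locally in $C^1$ on $\{\pm s>0\}$, to
\[
 \Big(|s|y_1e^{\ii\psi_1(\pm\infty)},\dots,|s|y_me^{\ii\psi_m(\pm\infty)},\ \tfrac12(s^2-|y|^2)\Big).
\]
The limit maps each half-space injectively onto almost all of a plane, and the reflection $s\mapsto-s$ reverses orientation. So the image of $Y$, suitably oriented, is asymptotic to $[P'\times\R]+[Q'\times\R]$. Identify the real axis of the last factor $\C$ with a line in $S$, and its imaginary axis with a line in $(P+Q)^\perp$. Then take the product with the orthogonal complement of the first line in $S$. The result is asymptotic to $[P]+[Q]$. It is diffeomorphic to $\R^n$, so it is not a product with a Lawlor neck. This proves Proposition \ref{prop:sharp}.\qed

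\section{Proofs of Theorems \ref{thm:main} and \ref{thm:local}}

\subsection{The strict case}

\begin{proof}[Proof of Theorem \ref{thm:main}\ref{it:strict}]
Let $z$ be a Lebesgue point of $\xi_T$ with density at least one. Regard $T$ as $R_i^{-2}$-stationary. By \eqref{eq:resh}, the balls $B_{R_i}(z)$ are admissible for large $i$, and $\be(\bC_0,z,R_i)\to0$. Corollary \ref{cor:tilt} gives $\tau(\xi_T(z))=0$. Now apply the last assertion of Lemma \ref{lem:limit}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:local}]
In forming $\be$, we use the bound $\Lambda_i+1/i$. By \eqref{eq:resh}, for large $i$ Corollary \ref{cor:tilt} applies to all the balls $B_{1/8}(z)$ with $z\in B_{3/4}$, and the excess tends to zero uniformly in $z$. In particular $\mu^\cB_{T_i}(B_{3/4})=0$. Write $\mu_i^E:=\mu^E_{T_i}$, and take $K$ from \eqref{eq:K}. We first observe:
\begin{itemize}
\item[$(*)$] For any $z_i\in B_{3/4}$ and $r_i\in(0,\frac1{8K}]$, the rescalings of $\mu_i^E$ by $z\mapsto(z-z_i)/r_i$ have locally bounded mass in $B_{2K}$, and every subsequential limit is zero or of the form $\cH^n\llcorner(a+E)$.
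\end{itemize}
If $r_i$ stays away from zero, this is \eqref{eq:resh}. If $r_i\to0$, then by Corollary \ref{cor:tilt} and Lemma \ref{lem:limit} any limit is a sum of translates of $E$ in all of $\R^N$. By admissibility, its mass ratios are at most $3/2$ along a sequence of radii tending to infinity. So there is at most one translate.

A plane meeting $\overline{B_1}$ has area greater than $\frac12\omega_nK^n$ in $B_K$. So by $(*)$, for large $i$, all $z\in B_{3/4}$ and all $r\le\frac1{8K}$, the inequality
\begin{equation}\label{eq:lower}
 \mu_i^E(B_r(z))\ge\tfrac12\omega_nr^n
\end{equation}
implies the same inequality with $Kr$ in place of $r$. At $\mu_i^E$-almost every $z$, it holds for all small $r$. Hence \eqref{eq:lower} holds for all $r\le1/8$ and all $z\in M_i^E:=\spt\mu_i^E\cap B_{3/4}$.

This lower bound turns weak convergence of the measures into Hausdorff convergence of their supports. So $M_i^E\to E$ locally in $B_{3/4}$, and by $(*)$ there are $\delta_i\to0$ with
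\begin{equation}\label{eq:reif}
 \dist_{\cH}\big(M_i^E\cap B_r(z),(z+E)\cap B_r(z)\big)\le\delta_ir\qquad\text{for }z\in M_i^E\cap\overline{B_{2/3}},\ r\le\tfrac1{8K}.
\end{equation}
Applying this with $r=2|z-z'|$ to nearby points $z,z'$, we see that $M_i^E\cap\overline{B_{2/3}}$ is a graph over a compact set $A_i\subset E$, with Lipschitz constant $o(1)$.

The set $A_i$ contains $E\cap B_{3/5}$. Indeed, suppose $y\in E\cap B_{3/5}$ has $d:=\dist(y,A_i)>0$. Then $d=o(1)$. Apply \eqref{eq:reif} with $r=2d$ at a point whose projection is nearest to $y$. This produces a point of $A_i$ within $3\delta_id$ of $y$, a contradiction.

By \eqref{eq:lower} and admissibility, both graphs have multiplicity one. So $T_i=[M_i^P]+[M_i^Q]$ in $B_{3/5}$. Any chord of $M_i^P\cap M_i^Q$ in this ball makes a small angle with both $P$ and $Q$, and hence with $S$. The intersection is therefore a Lipschitz graph over a subset of $S$, and has dimension at most $n-3$. Away from it, each $M_i^E$ is $\Lambda_i$-stationary. Since $M_i^E$ is a Lipschitz graph, the usual cut-off argument removes this closed $\cH^{n-1}$-null set. Allard's theorem and elliptic regularity, applied to each sheet, finish the proof.
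\end{proof}

\subsection{The equality case}\label{sec:equal}
Suppose $P\cap Q=0$, so that $W=P+Q$ and $m=n$. The cone $|P|+|Q|$ has multiplicity one and a smooth integrable link. By \cite{AA,Simon85}, it is the unique tangent cone at infinity of any $T$ asymptotic to it, and $T$ approaches it at a polynomial rate. As in \cite[Theorem 3.3]{Lee} and \cite[Lemma 2.1]{LW}, outside a compact set $T$ is then the sum of the graphs of functions $u_E:E\setminus B_{R_0}\to E^\perp$ with
\begin{equation}\label{eq:expansion}
 u_E(y)=a_E+b_E\,\Gamma(|y|)+O_\infty(|y|^{1-n}),\qquad
 \Gamma(r):=\begin{cases}\log r,&n=2,\\ r^{2-n}/(2-n),&n\ge3.\end{cases}
\end{equation}
Here $a_E,b_E\in E^\perp$, and $O_\infty(|y|^\kappa)$ denotes a term whose derivatives of each order $l\ge0$ are $O(|y|^{\kappa-l})$.

Let $T_R$ be the compactly supported current obtained by cutting both ends at $|y|=R$, and let $\nu$ be its outward conormal. On $\{|y|=R\}$ we have $\partial_ru_E=R^{1-n}b_E+O(R^{-n})$, and the tangential derivatives of $u_E$ are $O(R^{-n})$. So
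\begin{equation}\label{eq:conormal}
 \nu=\frac{y/R+\partial_ru_E}{\sqrt{1+|\partial_ru_E|^2}}+O(R^{1-2n}),
\end{equation}
and the boundary area element is $1+O(R^{-2n})$ times that of the sphere. The first variation along constant fields gives $b_P+b_Q=0$. Thus $b:=b_P=-b_Q$ lies in $W^\perp$. After a translation in $W$, we also have $a_P,a_Q\in W^\perp$. Up to this point no angle condition has been used.

\begin{proof}[Proof of Theorem \ref{thm:main}\ref{it:equal}]
Let $\varphi'$ be any common calibration of $P,Q$ in $W$, and define $\varphi,F$ by \eqref{eq:F}. For the vector field $x=\Pi z$, stationarity and Stokes' formula give
\[
 \int F\,d\|T_R\|=\int_{\spt\partial T_R}\langle x,\nu\rangle\,d\cH^{n-1}-\partial T_R(\iota_x\varphi).
\]
On each end $x=y+O_\infty(|y|^{1-n})$, where the error is orthogonal to $E$ and to $b$. By \eqref{eq:conormal},
\[
 \langle x,\nu\rangle=R-\tfrac12|b|^2R^{3-2n}+O(R^{2-2n}).
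\]
Since $\varphi'$ is critical at $\xi_E$, the pullback of $\iota_x\varphi$ to $\{|y|=R\}$ is $R+O(R^{1-2n})$ times the volume form. Adding the two ends and using Lemma \ref{lem:trace}, we obtain
\[
 0\le\int F\,d\|T_R\|=-|\Sph^{n-1}|\,|b|^2R^{2-n}+O(R^{1-n}).
\]
Hence $b=0$, and $F=0$ almost everywhere on $T$.

Let $w:=z-\Pi z$. This function is now bounded on $\spt T$, and $\int|\nabla^Tw|^2\,d\|T_R\|=\int_{\spt\partial T_R}\langle w,\nu\rangle=O(R^{-1})$. So $\nabla^Tw=0$ almost everywhere. In particular $w\equiv a_E$ on the end over $E$, and $f(w)|T|$ is a stationary varifold for every smooth $f\ge0$. Choose $f$ with zero set $\{a_P,a_Q\}$. Then $f(w)|T|$ has compact support, so it vanishes. Thus
\[
 \spt T\subset(a_P+W)\cup(a_Q+W).
\]
If $a_P\ne a_Q$, each of the two parts of $T$ is stationary with density one at infinity, and so is a plane. If $a_P=a_Q$, apply Theorem \ref{thm:LW} in $a_P+W$.
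\end{proof}

When $N=2n$, the identity $F=0$ says that $T$ is calibrated by every common calibration of $P$ and $Q$, as in \cite[Theorem 3.5]{Lee}. We use this below.

\subsection{Beyond the angle criterion}
Suppose that Theorem \ref{thm:main}\ref{it:gap} fails. In the coordinates \eqref{eq:normal} on $\R^{2n}=\C^n$, there are then planes $Q_i\to Q$ with
\[
 P\cap Q=0,\qquad\fd(P,Q_i)<0,\qquad\fd(P,Q)=0,
\]
and stationary integral cycles $T_i$ asymptotic to $[P]+[Q_i]$ which are not pairs of planes. Let $\omega$ and $\Omega$ be the standard symplectic form and holomorphic volume form. Then
\begin{equation}\label{eq:phases}
 \Omega(\xi_P)=\Omega(\xi_Q)=1,\qquad\Omega(\xi_{Q_i})=e^{\ii\,\fd(P,Q_i)}\ne1 .
\end{equation}

\begin{Claim}\label{claim:neck}
After translating, dilating and passing to a subsequence, $T_i=[M_i]$ for connected smooth submanifolds $M_i$ which converge locally smoothly to a translated Lawlor neck $\cL$. Moreover $\inf_{M_i}\re\Omega(\xi_{T_i})\to1$, and the second fundamental forms satisfy $|A|\le C(1+|z|)^{-1-\kappa}$, with $C,\kappa>0$ independent of $i$.
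\end{Claim}

\begin{proof}
Fix a small $\delta=\delta(n,\theta_*)>0$. Call $\overline{B_r(c)}$ a \emph{core} of $T_i$ if outside this ball $T_i$ is smooth with multiplicity one, and each point $z$ of its support there satisfies
\[
 |\xi_{T_i}(z)-\xi_E|\le\delta\quad\text{and}\quad\dist(z-c,E)\le\delta|z-c|
\]
for some $E\in\{P,Q_i\}$. Cores exist by \eqref{eq:expansion}.

Consider a core with $c=0$. The two choices of $E$ exclude each other. Over $E\setminus\overline{B_r}$, the projection of the part belonging to $E$ is a proper local diffeomorphism, with one sheet near infinity. So this part is the graph of a function $u$ on $E\setminus\overline{B_r}$, with $|Du|\le2\delta$ and $Du\to0$ at infinity. We claim that
\begin{equation}\label{eq:uniform}
 |Du|+|y||D^2u|\le C(r/|y|)^\kappa\qquad\text{for }|y|\ge4r,
\end{equation}
with $C,\kappa>0$ depending only on $n$. By interior estimates it suffices to bound $Du$.

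The minimal surface system reads $Lu:=g^{ab}\partial_a\partial_bu=0$. If $n\ge3$ and $\delta$ is small, then $L|Du|^2\ge(1-C\delta^2)|D^2u|^2\ge0$ and $L|y|^{-1/2}\le0$. The maximum principle gives $|Du|^2\le(r/|y|)^{1/2}$. If $n=2$, the complex gradient of each component of $u$ is a bounded quasiregular map with bounded distortion. In the complex variable $r/y$ it extends to the unit disc and vanishes at the origin. The interior H\"older estimate for such maps \cite[Sections 12.1--12.2]{GT} then gives \eqref{eq:uniform}.

Let $r_i$ be the infimum of the radii of all cores of $T_i$. If $r_i=0$, then \eqref{eq:uniform} shows that $\xi_{T_i}\in\{\xi_P,\xi_{Q_i}\}$ away from at most one point. Then $T_i$ is a pair of planes by Lemma \ref{lem:limit}, contrary to assumption. So we may normalize $T_i$ so that $r_i=1$ and $\overline{B_2}$ is a core.

The mass ratios are at most $2$. Along a subsequence, $T_i\to T$ as currents and $|T_i|\to V$ as varifolds. By \eqref{eq:uniform}, the blow-downs of $T$ and $V$ are $[P]+[Q]$ and $|P|+|Q|$. By monotonicity, either $V$ is a translate of $|P|+|Q|$, or its density is less than $2$ everywhere. In both cases $V$ has multiplicity one almost everywhere. By Allard's theorem, the convergence is smooth and single-sheeted near almost every point, so $V=|T|$.

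Thus Theorem \ref{thm:LW} applies to $T$. Suppose $T$ is a translate of $[P]+[Q]$, with vertex $c$. Smooth convergence away from $c$, together with \eqref{eq:uniform}, shows that $\overline{B_{1/2}(c)}$ is a core of $T_i$ for large $i$. This contradicts $r_i=1$. So $T$ is a translated Lawlor neck, and it is calibrated by $\re\Omega$ by Section \ref{sec:equal}. The remaining assertions follow from Allard's theorem on compact sets and from \eqref{eq:uniform} on the ends.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}\ref{it:gap}]
First let $n=2$. Then $\G\cong\Sph^2\times\Sph^2$, and $\re\Omega$ is a height function on one of the factors. The corresponding component of the Gauss map of $M_i$ is holomorphic, for a suitable orientation of $\Sph^2$ \cite{HO}. By Claim \ref{claim:neck} it takes values in a small disc. The two ends are conformally punctured discs, so this component is constant. This contradicts \eqref{eq:phases}.

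Now let $n\ge3$. Put $\omega_i:=\omega|_{M_i}$, and let $\vartheta_i:=\arg\Omega(\xi_{T_i})\in(-\pi/2,\pi/2)$. Planes calibrated by $\re\Omega$ are Lagrangian, so $\sup|\omega_i|\to0$. We show that
\begin{equation}\label{eq:dirac}
 |d\vartheta_i+d^*\omega_i|\le C|A|\,|\omega_i|^2 .
\end{equation}
Take an orthonormal frame $e_a$ which is geodesic at a given point, and let $C_{abc}:=\langle A(e_a,e_b),\ii e_c\rangle$. Then $\nabla_a\omega_i(e_b,e_c)=C_{acb}-C_{abc}$. By minimality, $d^*\omega_i(e_a)=-\sum_bC_{abb}$.

Next fix $a$. The frame is a complex basis of $\C^n$, so we can write $A(e_a,e_b)=\sum_cX_{bc}e_c$ with $X_{bc}\in\C$. Then $d\vartheta_i(e_a)=\im\tr X$. Taking Hermitian products with the frame gives $X(I+\ii H)=\ii(C_{abc})_{b,c}$, where $H_{bc}:=\langle e_b,\ii e_c\rangle=-\omega_i(e_b,e_c)$. The real part of $(I+\ii H)^{-1}$ is $(I+H^2)^{-1}$. So $d\vartheta_i(e_a)=\sum_bC_{abb}+O(|A||\omega_i|^2)$, which proves \eqref{eq:dirac}.

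By \eqref{eq:phases}, $\vartheta_i$ is not constant, so $\omega_i\not\equiv0$. Since $W^\perp=0$, we have $b_E=0$ in \eqref{eq:expansion}. As $P$ and $Q_i$ are Lagrangian, on each fixed $M_i$ we get $\omega_i=O_\infty(|z|^{-n})$ and $d\vartheta_i=O_\infty(|z|^{-n-1})$. This justifies the integrations by parts below. In particular $d\vartheta_i$ is $L^2$-orthogonal to $d^*\omega_i$, so \eqref{eq:dirac} gives
\[
 \|d^*\omega_i\|_{L^2}\le o(1)\,\big\||A|\,\omega_i\big\|_{L^2}.
\]

Let $\beta_i$ be the positive multiple of $\omega_i$ with
\begin{equation}\label{eq:norm}
 \int_{M_i}(1+|z|)^{-2-2\kappa}|\beta_i|^2=1 .
\end{equation}
Then $\beta_i$ is exact, $\int|A|^2|\beta_i|^2\le C$, and $\|d^*\beta_i\|_{L^2}\to0$. The Bochner formula and the Gauss equation give $\int|\nabla\beta_i|^2\le C$. Hardy's inequality on minimal submanifolds \cite{Carron}, which follows from $\Div_{M_i}(z/|z|^2)\ge(n-2)|z|^{-2}$, then gives
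\[
 \int_{M_i}|z|^{-2}|\beta_i|^2\le\frac4{(n-2)^2}\int_{M_i}|\nabla\beta_i|^2\le C .
\]
Since $\kappa>0$, no part of the integral \eqref{eq:norm} escapes to infinity. By Rellich's theorem, a subsequence of $\beta_i$ converges in $L^2_{\rm loc}$ to a \emph{nonzero} $2$-form $\beta$ on $\cL\cong\R\times\Sph^{n-1}$, with
\[
 d\beta=d^*\beta=0,\qquad\int_\cL|z|^{-2}|\beta|^2<\infty .
\]
It pairs to zero with compactly supported closed $(n-2)$-forms, as the $\beta_i$ do. So $\beta$ is exact.

On each end of $\cL$, the metric in graph coordinates is $I+O_\infty(r^{-2n})$, where $r=|y|$. Interior estimates give $\beta=O_\infty(r^{1-n/2})$. The components of $\beta$ therefore tend to zero and have Euclidean Laplacian $O_\infty(r^{-2n-2})$. Hence $\beta=r^{2-n}\beta_0+O_\infty(r^{1-n})$ for a constant $2$-form $\beta_0$. The leading terms of $d\beta=d^*\beta=0$ give $dr\wedge\beta_0=0$ and $\iota_{\partial_r}\beta_0=0$. So $\beta_0=0$, and $|\beta|=O(r^{1-n})$.

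Finally, use the coordinates $(s,u)$ of \eqref{eq:neck} on $\cL$. By \eqref{eq:metric}, the metric is comparable to $ds^2+(1+s^2)g_{\Sph^{n-1}}$. Choose a $1$-form $\gamma_0$ on $\Sph^{n-1}$ whose differential is the pullback of $\beta$ to $\{s=0\}$, and set $\gamma:=\gamma_0+\int_0^s\iota_{\partial_s}\beta\,ds'$. Then $d\gamma=\beta$ and $|\gamma|=O(|s|^{-1}\log|s|)$. By Stokes' formula,
\[
 \int_{\{|s|<R\}}|\beta|^2=\int_{\partial\{|s|<R\}}\gamma\wedge*\beta=O(R^{-1}\log R).
\]
Thus $\beta=0$, a contradiction.
\end{proof}

\end{document}
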